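# The optimal constants in Khintchine's inequality for all exponents $p>q\ge 2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be a weighted sum of independent random signs and let $G$ be a standard Gaussian variable. We prove that $\|S\|_p/\|G\|_p$ is strictly decreasing in $p\in[2,\infty)$, with a deficit of optimal order. Hence the best constant in $\|S\|_p\le C_{p,q}\|S\|_q$ is $\|G\|_p/\|G\|_q$ for all real $p>q\ge2$. We also prove that the Gaussian constant is optimal for $1\le q\le 2$ and $p\ge5$, and that neither threshold, $1$ or $5$, can be lowered.

## 1. Introduction

Let $\varepsilon_1,\varepsilon_2,\dots$ be independent uniform random signs. A *Rademacher sum* is a finite sum $S=\sum a_i\varepsilon_i$ with real coefficients, not all zero. For $p>q>0$, let $C_{p,q}$ be the least constant such that $\|S\|_p\le C_{p,q}\|S\|_q$ for every Rademacher sum. Put
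$$\gamma_p=\|G\|_p=\sqrt2\Big(\frac{\Gamma(\frac{p+1}2)}{\sqrt\pi}\Big)^{1/p},\qquad \kappa(S)=\frac{\sum a_i^4}{(\sum a_i^2)^2}.$$
The central limit theorem gives $C_{p,q}\ge\gamma_p/\gamma_q$.

### Previous results

For $q\ge2$, the equality $C_{p,q}=\gamma_p/\gamma_q$ was known in three cases.

* **$q=2$.** This is due to Khintchine [13] for even $p$, to Whittle [18] and Young [19] for $p\ge3$, and to Haagerup [10] for all $p>2$.
* **$p$ and $q$ both even integers.** This is due to Czerwiński [6] when $q$ divides $p$, and to Nayar and Oleszkiewicz [14] in general. See also [11].
* **$q=4$.** This is due to Barański, Murawski, Nayar and Oleszkiewicz [2].

To our knowledge all other cases with $q\ge2$ were open, including $C_{4,3}$.

For $q<2$, Szarek [16] found $C_{2,1}$ and Haagerup [10] found every $C_{2,q}$. The latter is Gaussian exactly when $q\ge q_0\approx1.847$, so $C_{p,q}$ is also Gaussian for $q_0\le q\le2\le p$.

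On the side of stability, Jakimiuk [12] improved the $L_p$–$L_2$ inequality for $p\ge3$ by a deficit proportional to $\kappa(S)$. Gao and Qian [7] found the best coefficient of this deficit for $p\ge4$, as well as the finite-dimensional $L_p$–$L_4$ constants for $p\ge5$. Stability for even exponents is studied in [5].

### New results

**Theorem 1.** *Let $2\le q<p<\infty$ and $\tau_p=15^{1-p/2}/2000$. Every Rademacher sum satisfies*
$$\|S\|_p\le\frac{\gamma_p}{\gamma_q}\Big(\frac qp\Big)^{\tau_p\kappa(S)}\|S\|_q .$$
*In particular, $C_{p,q}=\gamma_p/\gamma_q$ for all real $p>q\ge2$.*

This also extends Jakimiuk's Gaussian stability theorem to every pair $p>q\ge2$. The linear dependence on $\kappa$ is optimal (Section 8). We have not optimized $\tau_p$.

**Theorem 2.**

1. *If $1\le q\le2$ and $p\ge5$, then $C_{p,q}=\gamma_p/\gamma_q$.*
2. *If $1<p<5$, then $C_{p,1}>\gamma_p/\gamma_1$.*
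3. *If $0<q<1$, then $C_{p,q}>\gamma_p/\gamma_q$ for every $p>q$.*

Thus the $L_p$–$L_1$ inequality has a phase transition exactly at $p=5$, where its sharp form is
$$\mathbb E|S|^5\le2\pi^2\,(\mathbb E|S|)^5 .$$
In the previously known cases, the extremal law is that of $G$ or of $\varepsilon_1+\varepsilon_2$. Since $2\pi^2>16$, Theorem 2 shows that neither is extremal for $q=1$ and $p$ slightly below $5$. We do not determine the constants in parts 2 and 3.

**Corollary 3.** *In the ranges of Theorem 1 and Theorem 2(1), the constant $\gamma_p/\gamma_q$ remains optimal for coefficients in a Hilbert space. It also remains optimal when the signs are replaced by independent variables uniform on $[-1,1]$.*

*Proof.* For the first claim, write $|x|=\gamma_q^{-1}\|\langle x,\mathbf G\rangle\|_q$, where $\mathbf G$ is a standard Gaussian vector in the real span of the coefficients. Apply Minkowski's integral inequality and then the scalar result. For the second, note that $\sum_{j\ge1}2^{-j}\varepsilon_j$ is uniform on $[-1,1]$. Optimality follows from the central limit theorem. ∎

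### Method

Section 3 uses duality to show that the infinitesimal form of Theorem 1 passes from $p$ to $p+2$. It starts from the replacement identity of [2, Lemma 4], a case of the zero-bias transform [8], which Tang and Tkocz [17] used to link the first and third moments.

This leaves $2\le p\le4$. If one coefficient dominates, we use hypercontractivity. Otherwise we use Haagerup's Fourier representation and AM–GM step [10], together with a new monotonicity property of the difference of the two characteristic functions. The proof does not assume Haagerup's inequality. All decimals below are evaluations of explicit constants.

## 2. Notation and two facts

For a random variable $X$, write
$$m_p(X)=\frac{\mathbb E|X|^p}{\gamma_p^p},\qquad N_p(X)=\frac{\|X\|_p}{\gamma_p},\qquad D_p(X)=p^2\,\partial_p\log\|X\|_p,$$
and
$$\Lambda_p(X)=-p\,\partial_p\log N_p(X)=\log N_p(X)-\partial_p\log m_p(X)=\frac{D_p(G)-D_p(X)}p. \tag{1}$$
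Since $\tau_p$ decreases in $p$, Theorem 1 follows by integration from
$$\Lambda_p(S)\ge\tau_p\,\kappa(S)\qquad(p\ge2). \tag{2}$$

Let $\psi=\Gamma'/\Gamma$ and let $\gamma_{\rm E}=0.5772\ldots$ be Euler's constant. The standard bound $\psi'(z)>\frac1z+\frac1{2z^2}$ gives
$$\partial_pD_p(G)=\frac p4\,\psi'\Big(\frac{p+1}2\Big)>\frac{p(p+2)}{2(p+1)^2}=\partial_p\frac{p^2}{2(p+1)}.$$
Also $D_{0+}(G)=0$ and $D_2(G)=2-\gamma_{\rm E}-\log2=0.7296\ldots$. Therefore
$$D_p(G)\ge\frac{p^2}{2(p+1)}\quad(p>0),\qquad D_p(G)\ge\frac{p^2}{2(p+1)}+0.062\quad(p\ge2). \tag{3}$$

We also use Bonami's hypercontractive inequality [3]. For a Rademacher sum $R$, a real number $b$ and $1\le r<r'$,
$$\Big\|b+\sqrt{\tfrac{r-1}{r'-1}}\,R\Big\|_{r'}\le\|b+R\|_r. \tag{4}$$

## 3. Raising the exponent by two

Let $U$ be uniform on $[-1,1]$ and independent of the signs. Put $S_i=S-a_i\varepsilon_i+a_iU$. For $r\ge0$, conditioning on the other signs and using the fundamental theorem of calculus gives
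$$\mathbb E\big[\varepsilon_i|S|^{r}S\big]=(r+1)\,a_i\,\mathbb E|S_i|^{r}. \tag{5}$$
Multiply by $a_i$ and sum over $i$. Since $\gamma_{r+2}^{r+2}=(r+1)\gamma_r^r$, we get
$$m_{r+2}(S)=\sum_i a_i^2\,m_r(S_i). \tag{6}$$

**Proposition 4.** *Let $r\ge2$ and $\tau>0$. Suppose that all Rademacher sums satisfy $N_r\le N_2$ and $\Lambda_r\ge\tau\kappa$. Then they all satisfy $N_{r+2}\le N_2$ and $\Lambda_{r+2}\ge\tau\kappa/15$.*

*Proof.* Write $U=\sum_{j\ge1}2^{-j}\varepsilon_j'$. This exhibits $S_i$ as a uniform limit of Rademacher sums. The functions $|x|^r$ and $|x|^r\log|x|$ are continuous, so the hypotheses pass to $S_i$. As $\sum_j16^{-j}=1/15$ and $\|S_i\|_2\le\|S\|_2$, we obtain
$$N_r(S_i)\le\|S\|_2,\qquad\Lambda_r(S_i)\ge\tau\kappa(S)/15.$$
Put $p=r+2$. The first bound and (6) give $N_p\le N_2$ for all Rademacher sums.

Both $\Lambda_p$ and $\kappa$ are scale invariant, so we may assume $N_p(S)=1$. Put
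$$y_i=m_r(S_i),\qquad w_i=a_i^2y_i,\qquad b_i=a_iy_i,\qquad S'=\sum b_i\varepsilon_i .$$
By (6), $\sum w_i=1$. By (5), Hölder's inequality and $N_p(S')\le N_2(S')$,
$$\sum b_i^2=\gamma_p^{-p}\,\mathbb E\big[S'|S|^{p-2}S\big]\le N_p(S')\,N_p(S)^{p-1}\le\Big(\sum b_i^2\Big)^{1/2}.$$
Hence $\sum w_iy_i=\sum b_i^2\le1$, and Jensen's inequality gives $\sum w_i\log y_i\le0$.

Now differentiate (6) in the exponent, keeping the coefficients fixed, and use (1):
$$\Lambda_p(S)=-\sum_i w_i\,\partial_r\log m_r(S_i)=\sum_iw_i\Lambda_r(S_i)-\frac1r\sum_iw_i\log y_i\ge\frac{\tau\kappa(S)}{15}.\qquad∎$$

It therefore suffices to prove
$$\Lambda_p(S)\ge\kappa(S)/2000\qquad(2\le p\le4). \tag{7}$$
Indeed, (7) implies $N_p\le N_2$ on $[2,4]$, and iterating Proposition 4 gives (2).

## 4. Proof of (7) when one coefficient dominates

Suppose $a_1^2\ge\frac23\sum a_i^2$, and rescale so that $a_1=1$. Put $R=\sum_{i\ge2}a_i\varepsilon_i$ and $Z=1+R$. Then $\mathbb ER^2\le\frac12$, and $|S|$ has the same law as $|Z|$. Let $r=p-2$ and
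$$A=\mathbb E\big[|Z|^rZ\big],\qquad B=\mathbb E\big[R|Z|^rZ\big],\qquad\text{so that}\quad A+B=\mathbb E|Z|^p .$$
Apply (4) with exponents $p<p'$ and differentiate at $p'=p$. This gives an instance of Gross's logarithmic Sobolev inequality [9]:
$$D_p(S)\le\frac{p^2}{2(p-1)}\cdot\frac B{A+B}. \tag{8}$$

The symmetry of $R$ gives two lower bounds on $A$:
$$A=\frac{r+1}2\,\mathbb E\int_{R-1}^{R+1}|t|^r\,dt\ge1,\qquad A=\mathbb E|Z|^r+\mathbb E\big[R|1+R|^r\big]\ge\mathbb E|Z|^r .$$
As in (5), we have $B=(p-1)\sum_{i\ge2}a_i^2\,\mathbb E|Z_i|^r$, where $Z_i$ is $Z$ with $\varepsilon_i$ replaced by $U$. This replacement does not increase the expectation of a convex function.

If $1\le r\le2$, then $\mathbb E|Z_i|^r\le\mathbb E|Z|^r\le A$. Thus $B\le\frac{p-1}2A$, and (8) gives $D_p(S)\le\frac{p^2}{2(p+1)}$.

If $0\le r\le1$, use $\max(1,|y|)\le1+y^4/9$ and $\mathbb ER^4\le3(\mathbb ER^2)^2\le\frac34$ to get
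$$\mathbb E|Z_i|^r\le(\mathbb E|Z|)^r=\big(\mathbb E\max(1,|R|)\big)^r\le\tfrac{13}{12}\le\tfrac{13}{12}A .$$
Thus $B\le\frac{13}{24}(p-1)A$. Since $p\le3$ here, (8) gives
$$D_p(S)\le\frac{p^2}{2(p+11/13)}=\frac{p^2}{2(p+1)}+\frac{p^2}{(13p+11)(p+1)}\le\frac{p^2}{2(p+1)}+0.045 .$$

In both cases (1) and (3) give $\Lambda_p(S)\ge0.017/4$. Since $\kappa\le1$, this proves (7).

## 5. Estimates for the characteristic function

Throughout Sections 5 and 6 we put $x_i=a_i^2$ and assume
$$\sum x_i=1,\qquad\tfrac23\ge x_1\ge x_2\ge\dots\ge x_n>0. \tag{9}$$
Then $\kappa=\sum x_i^2$. For $u\ge0$, define
$$F(u)=\mathbb E\cos(\sqrt{2u}\,S)=\prod_i\cos\sqrt{2x_iu},\qquad\Delta(u)=e^{-u}-F(u).$$
Near zero, $\Delta(u)=\kappa u^2/3+O(u^3)$.

For non-integer $s>0$, let $[f]_s$ denote $f(u)$ minus its Taylor polynomial at $0$ of degree $\lfloor s\rfloor$. By scaling, the absolutely convergent integral $\int_0^\infty[\cos(y\sqrt{2u})]_s\,u^{-s-1}du$ is a constant multiple of $|y|^{2s}$. Its average over $y=G$ is $\int_0^\infty[e^{-u}]_s\,u^{-s-1}du=\Gamma(-s)$. Hence
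$$1-m_{2s}(S)=\frac1{\Gamma(-s)}\int_0^\infty[\Delta]_s\,u^{-s-1}\,du. \tag{10}$$
Here $[\Delta]_s=\Delta$ for $s<2$, and $[\Delta]_s=\Delta-\kappa u^2/3$ for $2<s<3$.

Following [10], set $f_y(u)=|\cos\sqrt{2yu}|^{1/y}$. The AM–GM inequality gives
$$|F|=\prod_if_{x_i}^{x_i}\le\sum_ix_if_{x_i}. \tag{11}$$

The first lemma is a quantitative integral inequality of Haagerup's type. Its proof uses level sets, in the spirit of Nazarov and Podkorytov [15].

**Lemma 5.** $\displaystyle\int_0^\infty\big(e^{-u}-|F(u)|\big)\frac{du}{u^2}\ge\frac\kappa{250}$.

*Proof.* The substitution $t=\sqrt{2yu}$ gives
$$\int_0^\infty(e^{-u}-f_y)\frac{du}{u^2}=4y\,I(1/y),\qquad I(\nu)=\int_0^\infty\big(e^{-\nu t^2/2}-|\cos t|^\nu\big)\frac{dt}{t^3}.$$
By (11), it suffices to show $I(\nu)\ge10^{-3}$ for $\nu\ge3/2$.

Put $\ell(t)=-\log\cos t$ on $[0,\pi/2)$. The product formula for the cosine gives
$$\frac{2\ell(t)}{t^2}=\sum_{k\ge0}\beta_kt^{2k},\qquad\beta_k=\frac2{k+1}\sum_{j\ge1}\Big(\frac2{(2j-1)\pi}\Big)^{2k+2}.$$
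The sequence $(\beta_k)$ is log-convex and begins $1,\frac16,\frac2{45}$. So $1-\frac{\beta_{k-1}}{6\beta_k}-\frac{\beta_{k-2}}{60\beta_k}$ is nondecreasing for $k\ge2$, and it vanishes at $k=2$. Multiplying power series, we get $\frac{2\ell}{t^2}\big(1-\frac{t^2}6-\frac{t^4}{60}\big)\ge1$. Equivalently,
$$\frac1{2t^2}-\frac1{4\ell(t)}\ge\frac1{12}+\frac{t^2}{120}.$$

At height $\cos^\nu t$, the horizontal segment between the graph of $\cos^\nu\cdot\mathbf 1_{[0,\pi/2]}$ and the Gaussian graph is $(t,\sqrt{2\ell(t)})$. Integrating over heights,
$$\begin{aligned}\int_0^\infty\big(e^{-\nu t^2/2}-\mathbf 1_{t<\pi/2}\cos^\nu t\big)\frac{dt}{t^3}&=\int_0^{\pi/2}\Big(\frac1{2t^2}-\frac1{4\ell(t)}\Big)\,d(-\cos^\nu t)\\&\ge\frac1{12}+\int_0^{\pi/2}\frac t{60}\cos^\nu t\,dt .\end{aligned}$$

By periodicity,
$$\int_{\pi/2}^\infty|\cos t|^\nu\frac{dt}{t^3}=\int_0^{\pi/2}W(t)\cos^\nu t\,dt,\qquad W(t)=\sum_{j\ge1}\big[(j\pi-t)^{-3}+(j\pi+t)^{-3}\big].$$
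The function $W$ is a power series in $t^2$ with positive coefficients. The first two are $w_0=2\zeta(3)/\pi^3=0.07753\ldots$ and $w_1=12\zeta(5)/\pi^5=0.04066\ldots$. Thus $(W-w_0-w_1t^2)/t^4$ is increasing. Since $W(\pi/2)=(14\zeta(3)-8)/\pi^3$, its value at $\pi/2$ is $0.01755\ldots$. Consequently, on $[0,\pi/2]$,
$$W(t)-\frac t{60}\le Q(t):=0.0776-\frac t{60}+0.0407\,t^2+0.0176\,t^4 .$$

On this interval $Q>0$ and $\cos^\nu t\le\frac12(\cos t+\cos^2t)$. The elementary integrals $\int_0^{\pi/2}t^k\cdot\frac12(\cos t+\cos^2t)\,dt$ for $k=0,1,2,4$ equal
$$0.89269\ldots,\qquad0.46882\ldots,\qquad0.36033\ldots,\qquad0.33788\ldots .$$
Hence $\int_0^{\pi/2}Q(t)\cos^\nu t\,dt<0.0821$, and $I(\nu)>\frac1{12}-0.0821>10^{-3}$. ∎

The second lemma describes the shape of $\Delta(u)/u^2$. Put
$$u_1=\frac{\pi^2}{8x_1}\ge\frac{3\pi^2}{16},\qquad u_*=\max\Big(u_1,\frac{3\pi^2}8\Big),\qquad\lambda_i=1-0.61x_i,\qquad\lambda=0.593 .$$
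Then $u_1$ is the first zero of $F$, and $\lambda\le\lambda_i\le1$.

**Lemma 6.** *There is a function $g\ge0$ on $(0,\infty)$ such that:*

* *(a) $\Delta=u^2g$ on $(0,u_1]$, and $\Delta\le u^2g$ on $[u_1,u_*]$;*
* *(b) $e^{-u}\le u^2g$ on $[u_1,\infty)$;*
* *(c) $e^{\lambda u}g(u)$ is nonincreasing;*
* *(d) $g(u)\le\frac13\sum_i x_i^2e^{-\lambda_iu}$.*

*Proof.* Put $P(z)=e^z\cos\sqrt{2z}$ and $\rho(z)=(e^{-z}-\cos\sqrt{2z})/z^2$, so that $\rho(0)=\frac13$. With $t=\sqrt{2z}$,
$$P'(z)=-\tfrac23ze^zJ(z),\qquad J(z)=\frac{3(\sin t-t\cos t)}{t^3}=1-\frac z5+\cdots .$$
The product formula for the Bessel function of order $3/2$ reads $J(z)=\prod_j(1-z/z_j)$. The zeros $z_j$ are real, the smallest is $\frac12(4.493\ldots)^2>10$, and $\sum1/z_j=\frac15$. So $\omega(z)=e^{z/5}J(z)$ is positive and decreasing on $[0,10]$, and $P$ decreases there.

Integrating $P'$ gives
$$e^z\rho(z)=\frac23\int_0^1\theta\,e^{4\theta z/5}\,\omega(\theta z)\,d\theta .$$
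For $0\le z\le\frac52$ this is positive, and its logarithmic derivative is at most
$$\frac45\cdot\frac{\int_0^1\theta^2e^{4\theta z/5}\omega(\theta z)\,d\theta}{\int_0^1\theta e^{4\theta z/5}\omega(\theta z)\,d\theta}\le\frac45\cdot\frac{\int_0^1\theta^2e^{2\theta}d\theta}{\int_0^1\theta e^{2\theta}d\theta}=\frac45\tanh1<0.61 .$$
The first inequality is Chebyshev's integral inequality, because $e^{(4z/5-2)\theta}\omega(\theta z)$ is nonincreasing in $\theta$. Thus $e^{0.39z}\rho(z)$ is positive and decreasing on $[0,\frac52]$.

Telescoping the difference of the two products in $\Delta$ gives
$$\frac{\Delta(u)}{u^2}=\sum_ix_i^2\rho(x_iu)\prod_{j<i}e^{-x_ju}\prod_{j>i}\cos\sqrt{2x_ju}=\sum_ix_i^2e^{-\lambda_iu}h_i(u),$$
where
$$h_i(u)=e^{0.39x_iu}\rho(x_iu)\prod_{j>i}P(x_ju).$$
On $[0,u_1]$, each $h_i$ is nonnegative and nonincreasing, with $h_i(0)=\frac13$.

For $u\le u_*$ we have $x_iu\le\pi^2/4<\frac52$ for all $i$. We also have $x_ju\le\pi^2/8$ for $j\ge3$, because $x_j\le\min(x_1,\frac13)$. So on $[0,u_*]$ the factors $e^{0.39x_iu}\rho(x_iu)$ and $P(x_ju)$ still decrease, and the only factor that can become negative is $P(x_2u)$ in $h_1$. It follows that $h_i(u)\le h_i(u_1)$ on $[u_1,u_*]$ for every $i$.

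Define
$$g(u)=\sum_ix_i^2e^{-\lambda_iu}\,h_i\big(\min(u,u_1)\big).$$
Properties (a), (c) and (d) follow at once. In (b), equality holds at $u_1$ since $F(u_1)=0$, and $u^2e^ug(u)$ is nondecreasing on $[u_1,\infty)$. ∎

## 6. Proof of (7) when no coefficient dominates

Assume (9). By continuity we may take $p=2s$ with $s=1+\delta$ and $0<\delta<1$. Put $d(s)=1-m_{2s}(S)$. By (10),
$$\frac{d(s)}s=\frac\delta{\Gamma(1-\delta)}\int_0^\infty\frac{\Delta(u)}{u^2}\,u^{-\delta}du .$$
The function $\Delta/u^2$ is bounded and is $O(u^{-2})$ at infinity, so we may differentiate under the integral:
$$\Big(\frac{d(s)}s\Big)'=\frac1{\Gamma(1-\delta)}\int_0^\infty\frac{\Delta(u)}{u^2}K(u)\,du,\qquad K(u)=u^{-\delta}\big(1+\delta\psi(1-\delta)-\delta\log u\big). \tag{12}$$
Let $c$ be the exponential average of $K$:
$$c=\lambda\int_0^\infty e^{-\lambda u}K(u)\,du=\Gamma(1-\delta)\,\lambda^\delta(1+\delta\log\lambda).$$
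Since $\log\lambda=-0.5225\ldots$, we have $c\ge0.28\,\Gamma(1-\delta)>0$.

**Lemma 7.** *The function $K-c$ changes sign exactly once, from $+$ to $-$, at a point $u_c\le1$. Moreover, $|K|\le c$ on $[3\pi^2/8,\infty)$.*

*Proof.* The function $K$ decreases from $+\infty$ to $0$ and is negative afterwards. So $K-c$ has exactly one sign change. We have $\psi(1-\delta)\le-\gamma_{\rm E}<\log\lambda$ and $\Gamma(1-\delta)\ge e^{\gamma_{\rm E}\delta}\ge\lambda^{-\delta}$. Therefore
$$K(1)=1+\delta\psi(1-\delta)\le1+\delta\log\lambda\le c,$$
which gives $u_c\le1$.

It remains to prove $-K(u)\le c$ for $u\ge3\pi^2/8$. Put $\eta=1-\delta$. Then $-\psi(\eta)=\frac1\eta-\psi(1+\eta)\le\frac1\eta+\gamma_{\rm E}$. Using $we^{-w}\le1/e$ twice,
$$-\eta K(u)\le\delta u^{-\delta}+\eta\,u^{-\delta}(\delta\log u-1+\gamma_{\rm E})\le\frac1{e\log u}+\eta\,e^{\gamma_{\rm E}-2}\le0.282+0.242\,\eta .$$
On the other hand, $\Gamma(1+\eta)\ge e^{-\gamma_{\rm E}\eta}$ and $\gamma_{\rm E}+\log\lambda<0.055$. Hence
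$$\begin{aligned}\eta c&=\Gamma(1+\eta)\,\lambda^{1-\eta}(1+\log\lambda-\eta\log\lambda)\\&\ge0.593\,(1-0.055\eta)(0.477+0.522\eta)\ge0.282+0.27\,\eta .\qquad∎\end{aligned}$$

We claim that for every $u>0$,
$$\Delta K\ge u^2g\cdot(K-c)+c\,\big(e^{-u}-|F|\big). \tag{13}$$

* On $(0,u_1]$ this is an equality, by Lemma 6(a) and $F\ge0$.
* On $[u_1,u_*]$ it follows from $K\le c$ and $e^{-u}-|F|\le\Delta\le u^2g$.
* On $[u_*,\infty)$ we have $|K|\le c$, so $\Delta K\ge e^{-u}(K-c)+c(e^{-u}-|F|)$. Now apply Lemma 6(b).

By the definition of $c$, Lemma 6(c) and Lemma 7,
$$\int_0^\infty g\,(K-c)\,du=\int_0^\infty\big(e^{\lambda u}g(u)-e^{\lambda u_c}g(u_c)\big)\big(K(u)-c\big)e^{-\lambda u}du\ge0 .$$
Divide (13) by $u^2$ and integrate. By (12) and Lemma 5,
$$\Big(\frac{d(s)}s\Big)'\ge\frac c{\Gamma(1-\delta)}\cdot\frac\kappa{250}\ge\frac\kappa{1000}.$$

Since $d(1)=0$, both $d(s)/s$ and $d(s)$ are nonnegative and increasing on $[1,2]$. Also $d(s)<1$. So every term of
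$$-2\log N_{2s}(S)=-\frac{\log(1-d(s))}s=\sum_{j\ge1}\frac{d(s)^{j-1}}j\cdot\frac{d(s)}s$$
is increasing, and the first term has derivative at least $\kappa/1000$. Hence $-\partial_p\log N_p(S)\ge\kappa/4000$, which gives (7). Together with Sections 3 and 4, **this proves Theorem 1.** ∎

## 7. Proof of Theorem 2(1)

By Theorem 1, it suffices to prove $N_q(S)\ge N_5(S)$ for $1\le q<2$. Normalize $\|S\|_2=1$, so that $N_5(S)\le1$, and let $x_1=\max a_i^2$.

By (3), $\gamma_q/\sqrt{q+1}$ is nondecreasing in $q$. So $\gamma_q^2\le(q+1)/3$ for $q\le2$. If $x_1\ge\frac23$, then (4) with $r=q$ and $r'=2$ gives
$$\|S\|_q^2\ge x_1+(q-1)(1-x_1)\ge\frac{q+1}3\ge\gamma_q^2 .$$
Thus $N_q\ge1\ge N_5$ in this case.

From now on assume (9). Define
$$d\mu=\frac{du}{2\sqrt\pi\,u^{3/2}}\ \text{ on }(0,\infty),\qquad L=\int(1-|F|)\,d\mu .$$
Note that $\int(1-e^{-bu})\,d\mu=\sqrt b$ for $b\ge0$. Let $\xi=x_I$, where the random index $I$ equals $i$ with probability $x_i$. Then $\mathbb E\xi=\kappa$. Put $V=\operatorname{Var}\xi=\sum x_i^3-\kappa^2$.

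We shall show that $m_q\ge\min(1,L)$ and $L\ge N_5$. Since $q\ge1$, these give $N_q\ge\min(1,L)\ge N_5$.

### Step 1: $m_q\ge\min(1,L)$

Put $s=q/2\in[\frac12,1)$ and $\varphi(u)=(u_1/u)^{s-1/2}$. By (10) and $\Gamma(-s)<0$,
$$m_q-1\ge M_s\int(e^{-u}-|F|)\,\varphi\,d\mu,\qquad M_s=\frac{2\sqrt\pi\,s\,u_1^{1/2-s}}{\Gamma(1-s)} .$$
The function $\log M_s$ is concave and vanishes at $s=\frac12$. Its derivative there is $\psi(\frac32)-\log u_1$, which is negative because $\psi(\frac32)=0.036\ldots$ and $u_1>1.85$. So $0<M_s\le1$.

Treating $u\le u_1$ and $u\ge u_1$ separately, Lemma 6(a)–(c) and $\varphi-1\ge\log\varphi$ give
$$(e^{-u}-|F|)(\varphi-1)\ge u^2g(u)(\varphi-1)\ge e^{\lambda u_1}g(u_1)\,u^2e^{-\lambda u}\log\varphi .$$
The $\mu$-integral of the right side is a nonnegative multiple of $\log(\lambda u_1)-\psi(\frac32)$. This number is positive because $\lambda u_1>1.09$. Hence $m_q\ge1+M_s(L-1)\ge\min(1,L)$.

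### Step 2: $m_5\le1-\frac54\kappa+\frac12(\kappa^2+V)$

By (10) with $s=\frac52$,
$$1-m_5=\frac{15}4\int\Big(\frac\kappa3-\frac\Delta{u^2}\Big)d\mu .$$
Lemma 6 gives $\Delta/u^2\le\frac13\sum x_i^2e^{-\lambda_iu}+u^{-2}|F|\,\mathbf 1_{u>u_*}$. Therefore
$$1-m_5\ge\frac54\sum_ix_i^2\sqrt{\lambda_i}-\frac{15}{8\sqrt\pi}\int_{u_*}^\infty|F|\,u^{-7/2}du. \tag{14}$$
By concavity on $[0,\frac23]$, we have $\sqrt{\lambda_i}\ge1-0.345x_i$.

To bound the last integral, use (11). For $y\le\frac23$ and $t=\sqrt{2yu}$, we have $f_y\le e^{-u}$ if $t\le\pi/2$, and $f_y\le|\cos t|^{3/2}$ otherwise. Thus
$$\int_{u_*}^\infty|F|\,u^{-7/2}du\le e^{-u_*}u_*^{-1/2}u_1^{-3}+2^{7/2}\sum_ix_i^{7/2}\int_{\pi/2}^\infty|\cos t|^{3/2}\frac{dt}{t^6}.$$
The first term is at most $0.007x_1^3$, since $u_*>3.7$. With $w=t-\pi/2\ge0$, we have
$$|\cos t|^{3/2}\le\min(1,w^{3/2})\le w^{3/2}-\tfrac32(w-1)_+ .$$
So the integral in $t$ is at most
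$$\frac{3\pi}{256}\Big(\frac2\pi\Big)^{7/2}-\frac3{40}\Big(1+\frac\pi2\Big)^{-4}<0.0059 .$$
Using $2^{7/2}x_i^{1/2}\le16/\sqrt3$, we get $\int_{u_*}^\infty|F|u^{-7/2}du\le0.062\sum x_i^3$. Now (14) gives
$$m_5\le1-\tfrac54\kappa+(0.432+0.066)\sum x_i^3\le1-\tfrac54\kappa+\tfrac12(\kappa^2+V).$$

### Step 3: $L\ge e^{-\kappa/4}+V/10$

Haagerup [10] computed
$$H(y):=\int(1-f_y)\,d\mu=\sqrt{\frac2\pi}\int_0^\infty\frac{1-|\cos(t\sqrt y)|^{1/y}}{t^2}\,dt=\frac{\Gamma(z+\frac12)}{\sqrt z\,\Gamma(z)},\qquad z=\frac1{2y}.$$
Integrating the identity $\psi(z+\frac12)-\psi(z)-\frac1{2z}=\frac12\int_0^\infty e^{-zt}\tanh(t/4)\,dt$ in $z$ gives
$$\log H(y)=-\int_0^\infty e^{-w}\,\frac{\tanh(yw/2)}{2w}\,dw .$$
So $H(y)\ge e^{-y/4}$, and $\log H$ is convex and decreasing. From $\psi(\frac54)-\psi(\frac34)=4-\pi$ we get $(\log H)'(\frac23)=-\frac98(\frac{10}3-\pi)$. Therefore
$$-H'(y)\ge\tfrac98\big(\tfrac{10}3-\pi\big)e^{-1/6}>0.1825\qquad(0<y\le\tfrac23). \tag{15}$$

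Put $T(y)=\int_{u_1}^\infty f_y\,d\mu$. Apply (11) on $(0,u_1)$. On $(u_1,\infty)$ apply Hölder's inequality instead, as in Ball's work [1]. This gives
$$L\ge\mathbb EH(\xi)+\Big(\mathbb ET(\xi)-e^{\mathbb E\log T(\xi)}\Big). \tag{16}$$
By Taylor's formula,
$$\mathbb EH(\xi)\ge\mathbb Ee^{-\xi/4}\ge e^{-\kappa/4}+\frac{e^{-1/6}}{32}V\ge e^{-\kappa/4}+0.026\,V .$$

For the bracket in (16) we use the Cartwright–Field inequality [4]: if $Y$ takes finitely many values in $(0,b]$, then $\mathbb EY-e^{\mathbb E\log Y}\ge\operatorname{Var}(Y)/(2b)$.

For $u<u_1$, the function $y\mapsto f_y(u)$ decreases on $(0,x_1]$, because the power series of $-\log\cos$ has nonnegative coefficients. Hence
$$T(y)+H(y)=\mu([u_1,\infty))+\int_0^{u_1}(1-f_y)\,d\mu$$
increases on $(0,x_1]$. By (15), $T(y')-T(y)\ge0.1825\,(y'-y)$ for $y<y'\le x_1$. Thus $\operatorname{Var}T(\xi)\ge0.1825^2\,V$.

Next, $\int_{\pi/2}^\infty t^{-2}\cos^2t\,dt=\operatorname{Si}(\pi)-\frac\pi2<0.2812$. Hölder's inequality therefore gives
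$$T(\xi)\le T(x_1)=\sqrt{\frac{2x_1}\pi}\int_{\pi/2}^\infty|\cos t|^{1/x_1}\frac{dt}{t^2}\le\sqrt{\frac4{3\pi}}\;0.2812^{3/4}\Big(\frac2\pi\Big)^{1/4}<0.225 .$$
So the bracket in (16) is at least $0.1825^2V/0.45\ge0.074\,V$. This completes Step 3.

### Step 4: $L\ge N_5$

Step 3 gives $L^5\ge e^{-5\kappa/4}+\frac12e^{-\kappa}V$. Also $V\le\kappa^{3/2}-\kappa^2\le\kappa/4$ and $1-e^{-\kappa}\le\kappa$. By Step 2,
$$\begin{aligned}L^5-m_5&\ge e^{-5\kappa/4}-1+\tfrac54\kappa-\tfrac12\kappa^2-\tfrac12(1-e^{-\kappa})V\\&\ge e^{-5\kappa/4}-1+\tfrac54\kappa-\tfrac58\kappa^2 .\end{aligned}$$
By (9), the vector $(x_i)$ is majorized by $(\frac23,\frac13,0,\dots)$, so $\kappa\le\frac59$. The function $(e^{-5\kappa/4}-1+\frac54\kappa)/\kappa^2$ is decreasing, and its value at $\frac59$ is $0.627\ldots>\frac58$. Hence $L^5\ge m_5$. This proves Theorem 2(1). ∎

## 8. Sharpness: proof of Theorem 2(2) and 2(3)

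Let $\bar S_n=n^{-1/2}\sum_{i\le n}\varepsilon_i$, with $n\to\infty$ through even integers. For $p>4$ we have the standard expansion
$$N_p(\bar S_n)=1-\frac{p-2}{12n}+o(1/n). \tag{17}$$
To see this, replace the signs by Gaussians one at a time and expand $\Phi(x)=|x|^p$ to fourth order. The intermediate sums converge in law to $G$, uniformly in the step, and their moments of each order are bounded. So each replacement adds $(\mathbb E\Phi^{(4)}(G)+o(1))/(12n^2)$ to the expectation. Since $\mathbb E\Phi^{(4)}(G)=p(p-2)\gamma_p^p$, (17) follows.

By Theorem 1 and (17), $N_p(\bar S_n)=1-O(1/n)$ for every $p\ge2$. As $\kappa(\bar S_n)=1/n$, the order of the deficit in Theorem 1 is optimal.

**Part 2.** For even $n$ we have $F=f_{1/n}\ge0$. So
$$N_1(\bar S_n)=H(1/n)=1-\frac1{4n}+O(n^{-2}).$$
If $4<p<5$, then (17) gives $N_p(\bar S_n)>N_1(\bar S_n)$ for large $n$. Theorem 1 extends this to $2\le p<5$.

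If $1<p<2$, the sum $\varepsilon_1+\varepsilon_2$ gives $C_{p,1}\ge2^{1-1/p}$. Hölder's inequality between the exponents $1$ and $2$ gives $\gamma_p/\gamma_1\le(\pi/2)^{1-1/p}$, which is smaller.

**Part 3.** Let $0<r<2$. By (10),
$$|\Gamma(-\tfrac r2)|\,\big(1-m_r(\bar S_n)\big)=\int_{u_1}^\infty F\,u^{-1-r/2}du-\int_0^\infty\big(e^{-u}-F\,\mathbf 1_{u<u_1}\big)u^{-1-r/2}du .$$
The second integral is $O(1/n)$ by Lemma 6. The first is a constant multiple of $n^{-r/2}\int_{\pi/2}^\infty t^{-1-r}\cos^nt\,dt$, which has exact order $n^{-(1+r)/2}$.

So for $0<q<1$, the quantity $1-N_q(\bar S_n)$ is eventually positive and has exact order $n^{-(1+q)/2}$. For every $p>q$, on the other hand,
$$1-N_p(\bar S_n)=O\big(n^{-1}+n^{-(1+p)/2}\big)=o\big(n^{-(1+q)/2}\big).$$
Thus $N_p(\bar S_n)>N_q(\bar S_n)$ for large even $n$. ∎
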